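\documentclass[10pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Cb}{\mathbb{C}_p^{\flat}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\At}{\widetilde{A}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}

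\begin{document}

\title[lifts of the field of norms]{NORMAL FORMS AND LIFTS\\ FOR FIELDS OF NORMS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{field of norms} of a totally ramified $p$-adic Lie extension is a local field of characteristic $p$ with an action of the Galois group. Berger asked when this action lifts to characteristic zero, together with the Frobenius. We determine the Lie algebras for which this can happen: they are the abelian ones and the algebras $\mathfrak{sl}_1(D)$, where $D$ is a quaternion division algebra over a $p$-adic field. In particular, some nonabelian extensions admit a lift.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Description of the problem and motivation}

Let $K$ be a finite extension of $\Qp$, with residue field $k$ of cardinality $q=p^f$. Let $K_\infty/K$ be a totally ramified Galois extension whose group $\Gamma$ is a $p$-adic Lie group of dimension $d\geq1$, with Lie algebra $\g$. The theory of Fontaine and Wintenberger \cite{Wi} attaches to it a local field $\XX=k((\pi))$, the \emph{field of norms}, on which $\Gamma$ acts faithfully. To describe Galois representations by $(\varphi,\Gamma)$-modules in one variable, one needs the same picture in characteristic zero.

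\begin{defn}[Berger \cite{Be}]
Let $E$ be a finite extension of $\Qp$ with ring of integers $\OO$, uniformizer $\varpi$, and residue field identified with $k$. Let $A$ be the $\varpi$-adic completion of $\OO[[T]][1/T]$, so that $A/\varpi=\XX$ by $T\mapsto\pi$. A \emph{lift} of the field of norms consists of elements $P$ and $F_\gamma$ ($\gamma\in\Gamma$) of $A$, reducing to $\pi^q$ and $\gamma(\pi)$, such that the substitutions $\gamma\colon T\mapsto F_\gamma$ define an action of $\Gamma$ on $A$ which commutes with $\varphi\colon T\mapsto P$.
\end{defn}

Berger's question is: \emph{which extensions admit a lift?} Cyclotomic and Lubin--Tate extensions do \cite{Fo,KR}. Under the hypothesis $P\in\OO[[T]]$, called \emph{finite height}, Berger \cite{Be} proved that $\Gamma$ must be abelian. Lifts of finite height were studied further by Cais and Davis \cite{CD} and by Poyeton \cite{Po}. For unrestricted $P$, Yuan \cite{Yu} recently proved non-liftability for the false Tate curve extension of $\Qp$. To our knowledge, no restriction valid for general $\Gamma$ was known, and neither was any lift with $\g$ nonabelian.

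Our approach has parallels with the way Marde\v si\'c, Resman, Rolin and \v Zupanovi\'c \cite{MRRZ} treat germs with power-log expansions. They regard a substitution as an operator given by Taylor's formula, normalize it by solving homological equations in an enlarged class of series, and pass to a logarithm to embed it in a flow. Here the enlarged class consists of series in a displacement $h$ from the generic point $T$. The normal form is a formal group, and each element of $\Gamma$ near $1$ embeds asymptotically in a flow of translations of this group. The classification then comes from the Lie brackets of these flows.

Several ideas are borrowed from earlier work. Our linearization is a generic-point version of Lubin's logarithm \cite{Lu2}, and is close to the canonical coordinates of an ordinary Frobenius lift \cite{Mo}. The integrality argument is in the spirit of Chai's rigidity theorem \cite{Ch}. Modifications of trivial bundles on the Fargues--Fontaine curve are used as in Scholze and Weinstein \cite{SW}. The construction in Section~\ref{sec:B} relies on the canonical subgroup of Katz and Lubin \cite{Ka} and on a ramification computation of Gross \cite{Gr}.

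\subsection{Overview of the results}

For a quaternion algebra $D$ over a finite extension $F_0$ of $\Qp$, we denote by $\mathfrak{sl}_1(D)$ the set of its elements of reduced trace zero, viewed as a Lie algebra over $\Qp$.

\begin{thmA}
If the field of norms of $K_\infty/K$ admits a lift, then $\g$ is abelian or isomorphic to $\mathfrak{sl}_1(D)$ for a quaternion \emph{division} algebra $D$ over a finite extension of $\Qp$.
\end{thmA}

\begin{thmB}
For every quaternion division algebra $D$ over a finite extension of $\Qp$, there is an extension $K_\infty/K$ with $\g\simeq\mathfrak{sl}_1(D)$ whose field of norms admits a lift.
\end{thmB}

Lubin--Tate extensions provide abelian Lie algebras of every dimension. Hence the two theorems give the exact list of Lie algebras of liftable extensions. Theorem~A makes no assumption on $p$, $K$, $E$ or the convergence of $P$. Theorem~B shows that the finite height hypothesis cannot be removed from Berger's theorem, or even weakened to overconvergence.

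The precise forms are given in Sections~\ref{sec:A} and~\ref{sec:B}. The precise form of Theorem~A also restricts the Sen operator, and so excludes many abelian extensions (Section~\ref{sec:ex}). We do not prove that every individual extension satisfying these restrictions admits a lift.

\section{Fields of norms, period rings and asymptotic families}

In Sections 2--4 we assume that a lift is given. We may enlarge $E$, provided that we make the corresponding unramified extension of $K$ and replace $\varphi$ by a power. So we assume that $E$ is Galois over $\Qp$, and put $m=[E:\Qp]$. We write $G'$ for an open subgroup of $G_K$ which fixes the image of $E$ in $\Cp$, and which we shrink when needed.

\subsection{Ramification and the Sen operator}

The tilt $\Cb$ is the completed algebraic closure of $\XX$, compatibly with $G_K$ \cite{Wi}. Let $v$ be its valuation with $v(\pi)=1$. Put $\delta_\gamma=\gamma(\pi)-\pi$ and $i(\gamma)=v(\delta_\gamma)$. Fix a small $\Ad$-stable lattice $\g_0\subset\g$, and let $\Gamma_n=\exp(p^n\g_0)$. By Sen \cite{Se1}, there is a constant $c$ such that the upper ramification groups satisfy $\Gamma^{en+c}\subset\Gamma_n\subset\Gamma^{en-c}$ for large $n$, where $e=e(K/\Qp)$. Passing to the lower numbering \cite[\S3.3]{Wi}, we get
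\begin{equation}\label{ram}
i(\gamma)\asymp p^{nd}\qquad(\gamma\in\Gamma_n\setminus\Gamma_{n+1}).
\end{equation}

Every continuous semilinear $\Cp$-representation of $G'$ has a functorial \emph{Sen operator} \cite{Se2}. On a vector which transforms by a character $\eta$, it is a scalar $\wt(\eta)$. The cyclotomic character $\chi$ has weight $1$. There is an element $\Theta\in\g\otimes\Cp$ which induces the Sen operator of every representation of an open subgroup of $\Gamma$. Moreover, \emph{no nonzero $\Qp$-linear form on $\g$ vanishes at $\Theta$} \cite{Se2}.

\subsection{Period rings and the curve}

Let $\At^+=\OO\otimes_{W(k)}W(\OO_{\Cb})$ and $\At=\OO\otimes_{W(k)}W(\Cb)$, with their $\OO$-linear $q$-Frobenius $\varphi$. Let $R$ be the completed maximal unramified extension of $A$. Its residue field is $\XX^{\mathrm{sep}}$, and it contains the completed maximal unramified extension $\breve\OO$ of $\OO$. The map $\varphi$, the action of $G_K$ and the Taylor map
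\[
a\longmapsto a(T+h)=\sum_{j\ge0}\partial_j(a)h^j
\]
extend from $A$ to $R$. There is a unique $\varphi$-equivariant embedding $R\subset\At$ lifting $\XX^{\mathrm{sep}}\subset\Cb$. It sends $T$ to $\lim P^{\circ n}([\pi^{1/q^n}])$, and by uniqueness it commutes with $G_K$.

Let $\cX$ be the Fargues--Fontaine curve of $\Cb$, let $\cX_E=\cX\otimes E$, and let $B_E$ be the usual Fr\'echet completion of $\At^+[1/\varpi,1/[\pi]]$. We use the following facts from \cite{FF}.
\begin{enumerate}
\item Closed points have degree $1$, and semistable bundles of slope $0$ are trivial.
\item For $\mu\in E^\times$, the space $B_E^{\varphi=\mu}$ is the space of sections of a $G_K$-equivariant line bundle of degree $v_E(\mu)$ on $\cX_E$.
\item The curve $\cX$ has exactly one closed point $\infty$ with finite $G_K$-orbit. Its completed local ring is $B^+_{\mathrm{dR}}$. The $m$ points $y_\tau$ of $\cX_E$ above $\infty$ correspond to the embeddings $\tau\colon E\to\Cp$. Evaluation at $y_\tau$ is given by Fontaine's map $\theta_\tau\colon B_E\to\Cp$.
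\end{enumerate}
By Tate's theorem \cite{Ta}, $\Cp(n)^{G'}=0$ for $n\neq0$. Hence a $G'$-invariant rational function on $\cX_E$ has no zeros or poles, and belongs to $E$.

\subsection{Asymptotic families}

For $b\in\At$, let $\ord_N(b)$ be the supremum of the integers $l$ such that $b\in\varpi^N\At+[\pi]^l\At^+$. Consider a family $(b_\gamma)$ in $\At$, with $\gamma\to1$ and $\gamma\ne1$. We call it
\begin{itemize}
\item \emph{bounded}, if $\liminf\ord_N(b_\gamma)>-\infty$ for all $N$;
\item \emph{small}, if $\liminf\ord_N(b_\gamma)/i(\gamma)>0$ for all $N$;
\item \emph{negligible}, if $\ord_N(b_\gamma)/i(\gamma)\to\infty$ for all $N$.
\end{itemize}
We write $b_\gamma\approx b'_\gamma$ if the difference is negligible. Negligible families form an ideal in the ring of bounded families, and $b_\gamma$ is negligible as soon as $\varpi b_\gamma$ is.

A series $U\in\At[[h]]$ can be evaluated at a small family: we truncate $U$ at a degree which tends to infinity slowly enough as $\gamma\to1$. The result $U(b_\gamma)$ is well defined up to $\approx$, since for fixed $N$ the order of the term of degree $j$ is at least $c_Nj\,i(\gamma)-O_j(1)$, with $c_N>0$. Evaluation respects sums, products, composition and $\varphi^{\pm1}$. It extends to series with bounded denominators. We use the same language modulo $\varpi$, and for families indexed by pairs $(\gamma,\gamma')$, with $\min(i(\gamma),i(\gamma'))$ in place of $i(\gamma)$.

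\begin{lem}\label{small}
The family $\Delta_\gamma=F_\gamma-T$ and its derivative $\Delta'_\gamma$ are small. For $a\in A$, we have $\gamma(a)\approx a(T+\Delta_\gamma)$.
\end{lem}

\begin{proof}
We show that the $T$-adic order of $\Delta_\gamma$ modulo $\varpi^N$ is at least $c_Ni(\gamma)$ for $\gamma$ near $1$. This is clear for $N=1$. Write $\Delta_\gamma=\epsilon+\varpi^N\eta$, with $\epsilon\in T^M\OO[[T]]$. Since $P'\in\varpi A$, the identity $P(F_\gamma)=F_\gamma(P)$ gives
\[
\varpi^N\eta(P)\equiv P(T+\epsilon)-P(T)-\epsilon(P)\pmod{\varpi^{N+1}}.
\]
The right-hand side has order at least $M-O(1)$. So the reduction of $\eta$ has order at least $M/q-O(1)$, which completes the induction.

Since $T\equiv[\pi]$ modulo $\varpi$, we have $\ord_N\geq M-O(1)$ on $T^M\OO[[T]]$. This proves smallness. The last assertion is Taylor's formula, because $\partial_j(a)$ has a pole of order at most $j+O(1)$ modulo $\varpi^N$.
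\end{proof}

\section{Linearization in search of a normal form}

For $Q\in A$, put $Q_T(h)=Q(T+h)-Q(T)$. We write $\gamma_T$ for $(F_\gamma)_T$. Ring homomorphisms act on series in $h$ through their coefficients, and $U_{T+h}$ denotes the image of a series $U$ under the Taylor map.

\subsection{The homological equation}

\begin{prop}\label{lin}
There is a unique series $L(h)=h+\sum_{j\ge2}l_jh^j\in A[1/p][[h]]$ such that
\begin{equation}\label{hom}
\varphi(L)\circ P_T=P'\cdot L.
\end{equation}
Its derivative $L'(h)$ belongs to $1+hA[[h]]$, and
\begin{equation}\label{inv}
L_{T+h}(h')=\frac{L(h+h')-L(h)}{L'(h)},\qquad \gamma(L)\circ\gamma_T=F_\gamma'\cdot L.
\end{equation}
\end{prop}

\begin{proof}
In degree $j$, equation \eqref{hom} prescribes $l_j-(P')^{j-1}\varphi(l_j)$ in terms of the preceding coefficients. Since $0\neq P'\in\varpi A$, there is a unique solution.

Let $Q=P^{\circ n}$. Iterating \eqref{hom}, we get $Q_T/Q'=\varphi^n(L^{-1})(Q'L)/Q'$. As $Q'\to0$, this tends to $L$ coefficientwise. The series $Q_T/Q'$ satisfies the first identity of \eqref{inv}. Its derivative $Q'(T+h)/Q'(T)$ is integral, because $Q'$ is a power of $\varpi$ times a unit. Both properties pass to the limit. Finally, since $\gamma$ commutes with $\varphi$, the chain rule shows that $\gamma(L)\circ\gamma_T/F'_\gamma$ is another solution of \eqref{hom}.
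\end{proof}

\subsection{Integrality of the group law}

Put
\[
\Phi(h,h')=L^{-1}\big(L(h)+L(h')\big)=h+\sum_{j\geq1}a_j(h)h'^j.
\]

\begin{prop}\label{int}
The formal group law $\Phi$ has coefficients in $A$. Its reduction $\bar\Phi$ has height $d$, and
\begin{equation}\label{add}
\delta_{\gamma'\gamma}\approx\bar\Phi(\delta_\gamma,\delta_{\gamma'}).
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{small},
\begin{equation}\label{phiD}
\varphi(\Delta_\gamma)=\gamma(P)-P\approx P_T(\Delta_\gamma).
\end{equation}
Differentiating \eqref{hom} in $h$ and evaluating at $\Delta_\gamma$, we obtain
$\varphi(L'(\Delta_\gamma))\,\gamma(P')/P'\approx L'(\Delta_\gamma)$.
The chain rule gives $\varphi(F'_\gamma)=F'_\gamma\,\gamma(P')/P'$. So the small family $b_\gamma=F'_\gamma L'(\Delta_\gamma)-1$ satisfies $\varphi(b_\gamma)\approx b_\gamma$. As $\varphi^n$ multiplies orders by $q^n$, it is negligible. That is, $F'_\gamma\approx1/L'(\Delta_\gamma)$.

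By \eqref{inv}, we have
\[
\Phi(h,h')-h=L_{T+h}^{-1}\big(L(h')/L'(h)\big),\qquad \gamma_T(h')=\gamma(L)^{-1}\big(F'_\gamma L(h')\big).
\]
Thus $a_j(h)$ is a polynomial over $\mathbb{Q}$ in finitely many of the $l_i$, the $l_i(T+h)$ and $1/L'(h)$. Moreover, $\partial_j(F_\gamma)$ is the same polynomial in the $l_i$, the $\gamma(l_i)$ and $F'_\gamma$. Hence $a_j$ has bounded denominators, and
\begin{equation}\label{jets}
\partial_j(F_\gamma)\approx a_j(\Delta_\gamma).
\end{equation}

Suppose that $a_j\notin A[[h]]$. Choose $r>0$ such that $\varpi^ra_j$ is integral, with nonzero reduction $b_lh^l+b_{l+1}h^{l+1}+\cdots$, $b_l\ne0$. Since $\partial_j(F_\gamma)\in A$, the value of this reduction at $\delta_\gamma$ is negligible by \eqref{jets}. But its valuation is $v(b_l)+l\,i(\gamma)$ for $\gamma$ near $1$. This contradiction proves integrality.

Now $\delta_{\gamma'\gamma}=\delta_\gamma+\sum_{j\ge1}\partial_j(\bar F_\gamma)\delta_{\gamma'}^j$, and the $\partial_j(\bar F_\gamma)$ have no poles. So \eqref{jets} gives \eqref{add}. In particular, $\delta_{\gamma^p}\approx[p]_{\bar\Phi}(\delta_\gamma)$. Hence $i(\gamma^p)/i(\gamma)$ tends to $p^{\mathrm{ht}(\bar\Phi)}$, even if the height is infinite. By \eqref{ram}, the height is $d$.
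\end{proof}

\subsection{The normal form is constant}

We recall some facts on one-dimensional formal groups of finite height $d$. Over a separably closed field of characteristic $p$ they are all isomorphic \cite{La}. Over a complete Noetherian local ring with maximal ideal $\mathfrak m$, homomorphisms are determined by their reductions. Over such a ring, every deformation of a fixed law over $\mathbb F_p$ is isomorphic, by an isomorphism reducing to the identity, to exactly one member $S_u$, $u\in\mathfrak m^{d-1}$, of a universal family \cite{LT}. Over $\breve\OO$, an endomorphism $[\mu]$ is determined by its derivative $\mu$, and its reduction has height $d\,v_p(\mu)$ \cite{Lu1}.

\begin{prop}\label{const}
There are a formal group $S$ over $\OO$ of height $d$, an isomorphism $\iota\colon\Phi\to S$ over $R$, an element $\mu\in\OO$ and a map $\rho\colon G_K\to\OO^\times$ such that
\[
\varphi(\iota)\circ P_T=[\mu]\circ\iota,\qquad g(\iota)\circ g_T=[\rho(g)]\circ\iota\quad(g\in G_K).
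\]
The endomorphism $[\mu]$ of $S$ reduces to $y\mapsto y^q$, and $v_E(\mu)=m/d$.
\end{prop}

\begin{proof}
An element $r\in R$ with $r(T+h)=r$ belongs to $\breve\OO$. Indeed, its reduction is a $p^n$-th power for every $n$, so it lies in $\bar k$; we subtract a constant, divide by $\varpi$ and repeat.

Choose an isomorphism $\iota\colon\Phi\to S_u$ over $R$. By \eqref{inv}, the series $h'\mapsto\Phi(h,h')-h$ is an isomorphism $\Phi\to\Phi_{T+h}$ over $R[[h]]$, equal to the identity modulo $h$. It induces an isomorphism $S_u\to S_{u(T+h)}$ reducing to the identity. Hence $u(T+h)=u$, and $S=S_u$ is defined over $\breve\OO$. Likewise, a homomorphism $j$ over $R$ between groups of finite height defined over $\breve\OO$ is defined over $\breve\OO$, since $j_{T+h}$ and $j$ have the same reduction.

Let $\sigma\in\Gal(\XX^{\mathrm{sep}}/\XX)$ induce the Frobenius of $\bar k/k$. Then $j=\sigma(\iota)\circ\iota^{-1}\colon S\to\sigma(S)$ is defined over $\breve\OO$. The equation $\sigma(U)\circ j=U$ has an invertible solution $U\in y\breve\OO[[y]]$, found degree by degree, because $\sigma-1$ is surjective on $\breve\OO$ and on $\breve\OO^\times$. Changing the coordinate by $U$, we may assume that $S$ is defined over $\OO$.

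By \eqref{hom} and \eqref{inv}, $P_T\colon\Phi\to\varphi(\Phi)$ and $g_T\colon\Phi\to g(\Phi)$ are homomorphisms. This defines $[\mu]$ and $[\rho(g)]$ over $\breve\OO$. The series $P_T$ reduces to $h^q$, so $[\mu]$ reduces to $y^q$. Thus $v_p(\mu)=f/d$ and $v_E(\mu)=m/d$. All endomorphisms of $S$ commute with $[\mu]$. So their reductions are defined over $k$, and they are themselves defined over $\OO$.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

\subsection{Embedding in flows of translations}

Let $\mathfrak m^\flat$ be the maximal ideal of $\OO_{\Cb}$, with the group law of the reduction $\bar S$ of $S$. Multiplication by $p$ is bijective on $\mathfrak m^\flat$ and multiplies valuations by $p^d$. So $\mathfrak m^\flat$ is a $\Qp$-vector space. Put $y_\gamma=\bar\iota(\delta_\gamma)$.

\begin{prop}\label{z}
The limit $z(a)=\lim_np^{-n}y_{\exp(p^na)}$ exists for $a\in\g$, and defines an injective $\Qp$-linear map $z\colon\g\to\mathfrak m^\flat$. We have $z(\log\gamma)\approx y_\gamma$ and
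\[
g(z(a))=[\rho(g)]\,z(\Ad(g)a)\qquad(g\in G_K).
\]
\end{prop}

\begin{proof}
We have $v(y_\gamma)=i(\gamma)+O(1)$. By \eqref{add}, $y_{\gamma'\gamma}\approx y_\gamma+_{\bar S}y_{\gamma'}$, and so $y_{\gamma^p}\approx[p]y_\gamma$. By \eqref{ram}, for $a\neq0$ the terms of the sequence have bounded valuation, while the valuations of consecutive differences tend to infinity. So the limit exists and is nonzero. Summing the same differences gives $z(\log\gamma)\approx y_\gamma$. Additivity follows from
\[
\exp(p^n(a+b))\in\exp(p^na)\exp(p^nb)\,\Gamma_{2n-O(1)},
\]
and linearity from continuity. Finally, $g(\delta_\gamma)=\bar g_T(\delta_{g\gamma g^{-1}})$. Hence $g(y_\gamma)\approx[\rho(g)]y_{g\gamma g^{-1}}$ by Proposition~\ref{const}, and we pass to the limit.
\end{proof}

For $s\in\mathfrak m^\flat$, let $\{s\}=\lim_n[\mu^n]([s^{1/q^n}])\in\At^+$. This is the unique lift of $s$ with $\varphi\{s\}=[\mu]\{s\}$. By uniqueness, $s\mapsto\{s\}$ is a homomorphism, and it commutes with $G_K$ and with the endomorphisms of $S$. Let $\cL$ be the line bundle of degree $m/d$ on $\cX_E$ whose space of sections is $B_E^{\varphi=\mu}$. We define
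\[
\omega(a)=\log_S\{z(a)\}\in H^0(\cX_E,\cL),\qquad a\in\g.
\]
The map $\omega$ is $\Qp$-linear. It is injective: for $s\neq0$ and $j$ large, $[\mu^j]\{s\}$ is nonzero and arbitrarily small in a fixed Gauss norm of $B_E$, so its logarithm is nonzero. We view $\omega$ as a linear form on $\g$ with values in $\cL$. For the diagonal action of $G_K$, Proposition~\ref{z} says that
\begin{equation}\label{eig}
g\omega=\rho(g)\,\omega.
\end{equation}
In particular, $\rho$ is a continuous character.

\subsection{The form $\omega$ vanishes on the Sen operator}

\begin{prop}\label{sen}
At each point $y_\tau$ above $\infty$, the form $\omega(y_\tau)\in\g^*\otimes\Cp$ vanishes at $\Theta$.
\end{prop}

\begin{proof}
Write $z=z(\log\gamma)$. We first show that $\iota(\Delta_\gamma)\approx\{z\}$. Both families are small. Their difference $Z$ in the group $S$ is negligible modulo $\varpi$, and $\varphi(Z)\approx[\mu](Z)$ by \eqref{phiD}. For $r\ge1$, the series $[\mu]$ maps multiples of $\varpi^r$ to multiples of $\varpi^{r+1}$. By induction, $Z$ is negligible modulo every $\varpi^r$. Composing with $\iota^{-1}(y)=wy+\cdots$, where $w\in R^\times$, we obtain
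\[
\Delta_\gamma\approx w\{z\}+\{z\}^2\cdot(\text{a bounded family}).
\]

Fix $N$, and let $T_N$ and $w_N$ be the sums of the first $N$ terms of the Teichm\"uller expansions of $T$ and $w$. There is an integer $C_N$ such that, for $g\in G'$ with image $\gamma$ close to $1$,
\begin{equation}\label{trunc}
g(T_N)-T_N-w_N\{z\}\in[\pi]^{-C_N}\big(\varpi^N,\{z\}^2,[\pi]^{i(\gamma)}\big)\At^+.
\end{equation}
Here we use that $\At^+/\varpi^N$ injects into $\At/\varpi^N$.

Identify $E$ with $\tau(E)$, and put $\lambda=\theta_\tau\circ\omega$. Fix a small $\eta>0$ and choose $N$ with $|\varpi|^N\leq\eta^2$. For $n$ large, choose $l=l(n)$ with $|\mu|\eta<|p^n/\mu^l|\le\eta$. Then $p^{nd}/q^l\asymp\eta^{-d}$. We apply $\theta_\tau\varphi^{-l}$ to \eqref{trunc}, for $\gamma\in\Gamma_n$. In the following estimates, the constants do not depend on $\eta$, and $n$ is large in terms of $\eta$.

The images of $[\pi]^{-C_N}$ and of $w_N$ have absolute values tending to $1$ as $n\to\infty$. Call the second image $c_n$. By \eqref{ram}, the image of $[\pi]^{i(\gamma)}$ is at most $\exp(-c\eta^{-d})=O(\eta^2)$. If $v(s)\geq q^j$, then $\{s\}=[\mu^j]\{s^{1/q^j}\}$ gives $|\theta_\tau\{s\}|=O(|\mu|^j)$. So the image of $\{z\}$ is $O(\eta)$. Therefore this image differs by $O(\eta^2)$ from its logarithm, which is $\mu^{-l}\lambda(\log\gamma)$. With $b=\theta_\tau\varphi^{-l}(T_N)$, we conclude that
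\[
\big|g(b)-b-c_n\mu^{-l}\lambda(\log\gamma)\big|=O(\eta^2).
\]
Lemma~\ref{app} of the Appendix now gives $|c_n\mu^{-l}p^n\lambda(\Theta)|=O(\eta^2)$. Hence $|\lambda(\Theta)|=O(\eta)$, and $\eta$ is arbitrary.
\end{proof}

\subsection{The precise form of Theorem A}

\begin{thmA}[Precise form]
Suppose that the field of norms of $K_\infty/K$ admits a lift. Then one of the following holds.
\begin{enumerate}
\item[(a)] \emph{(Abelian case)} The algebra $\g$ is abelian. There are a field $F$ of degree $d$ over $\Qp$ and a linear isomorphism $\g\simeq F$ such that $\Theta$ lies in a single factor of $F\otimes\Cp=\Cp^d$.
\item[(b)] \emph{(Quaternionic case)} We have $\g\simeq\mathfrak{sl}_1(D)$, with $D$ a quaternion division algebra over a finite extension of $\Qp$. The element $\Theta$ lies in a single simple factor of $\g\otimes\Cp$, on which $\ad\Theta$ has eigenvalues $-1,0,1$.
\end{enumerate}
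\end{thmA}

\subsection{Proof of the precise form of Theorem A}

The proof has three parts. We first study the Galois conjugates of $\omega$. We then show that the kernel of $\omega$ is a Lie subalgebra, which leaves three cases. Finally, we examine these cases.

\medskip\noindent\textbf{Part 1 (the conjugates of $\omega$).}
The group $\Gal(E/\Qp)$ acts on $\cX_E$, commutes with $G_K$ and permutes the points $y_\tau$ simply transitively. Let $\omega^\sigma$ be the conjugate of $\omega$ by $\sigma$. It takes values in a line bundle $\cL^\sigma$ of degree $m/d$, and satisfies \eqref{eig} with the character $\sigma\circ\rho$.

\emph{The conjugates span $\g^*$ over the function field of $\cX_E$.} Indeed, the direct image of $\cL$ on $\cX$ is semistable of slope $1/d$, since its pullback is $\bigoplus\cL^\sigma$. Suppose that the map from $\g\otimes\OO_{\cX}$ to this direct image has rank $r<d$. The degree of its image is at least $0$ and at most $r/d$, so it is $0$. The kernel is then semistable of slope $0$, hence trivial. This contradicts the injectivity of $\omega$.

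Let $\cN\subset\g^*\otimes\OO_{\cX_E}$ be the sheaf of forms which vanish at $\Theta$ at all points above $\infty$. It has degree $-m$. By Proposition~\ref{sen}, any $d$ generically independent conjugates define an injection
\begin{equation}\label{basis}
(\cL^{\sigma_1})^{-1}\oplus\dots\oplus(\cL^{\sigma_d})^{-1}\longrightarrow\cN.
\end{equation}
The degrees agree, so it is an isomorphism. We will use the following consequences.
\begin{enumerate}
\item[(i)] Generically independent conjugates are independent in every fibre of $\cN$. The exterior product of $d$ of them has a simple zero at each $y_\tau$.
\item[(ii)] If the generic span of $l$ independent conjugates is stable under $\Gal(E/F_1)$, then the corresponding summand of $\cN$ descends to a bundle on $\cX_{F_1}$, of degree $-l[F_1:\Qp]/d$. In particular, this number is an integer.
\end{enumerate}
We also record two facts on eigenvectors of $G'$. Suppose that a nonzero section of a tensor product of the $\cL^\sigma$ transforms by a character $\eta$. Then its zeros lie above $\infty$, and its order at $y_\tau$ is $\wt(\tau\circ\eta)$, as its leading coefficient shows. Similarly, the leading coefficient of $\omega^\sigma$ at $y_\tau$ spans a $G'$-stable line in $\g^*\otimes\Cp$, so it is an eigenvector of $\ad^*\Theta$.

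\medskip\noindent\textbf{Part 2 (the Lie bracket).}
Let $\Omega(a,b)=\omega([a,b])$. We claim that $\omega\wedge\Omega=0$. This is clear if $d\leq2$. For $d\ge3$, consider the form of top degree
\[
\Xi=\omega\wedge\Omega\wedge\omega^{\sigma_1}\wedge\dots\wedge\omega^{\sigma_{d-3}}.
\]
At a point above $\infty$, all conjugates of $\omega$ vanish at $\Theta$, and $\Omega(\Theta,\cdot)=\omega\circ\ad\Theta$ is a multiple of $\omega$. So the contraction of $\Xi$ with $\Theta\neq0$ is zero, and $\Xi$ vanishes at this point. Thus $\Xi$ has $m$ zeros, while it is a section of a line bundle of degree $(d-1)m/d$. Hence $\Xi=0$. As the conjugates span $\g^*$, the claim follows.

The claim means that, over the function field of $\cX_E$, the hyperplane $\ker\omega$ is a Lie subalgebra. Let $\mathfrak i$ be the largest ideal which it contains. By \eqref{eig}, $\mathfrak i$ is stable under the diagonal action of $G'$. Being an ideal, it is also stable under $\Ad(G')$ for $G'$ small. Hence it is stable under the action of $G'$ on coefficients, and it is defined over $E$. Put $\q=(\g\otimes E)/\mathfrak i$. Then $\omega$ factors through $\q$, and $\g\to\q$ is injective.

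We now use Lie's theorem on subalgebras of codimension one, which holds over any field of characteristic zero \cite{Am}. It says that $\q$ is one-dimensional, or two-dimensional and nonabelian, or a form of $\mathfrak{sl}_2$. In the last case, $\ker\omega$ maps to a Borel subalgebra.

\medskip\noindent\textbf{Part 3 (the three cases).}

\smallskip
(a) \emph{$\q$ has dimension one.} Then $\g$ is abelian and $\omega=\beta\lambda$, with $\beta$ a nonzero section of $\cL$ and $\lambda\colon\g\to E$ injective. The $m$ forms $\lambda^\tau=\tau\circ\lambda$ span $\g^*\otimes\Cp$. Call $\lambda^\tau$ \emph{active} if $\lambda^\tau(\Theta)\ne0$. By Proposition~\ref{sen}, $\beta$ then vanishes at $y_\tau$. So at most $m/d$ of the forms are active.

Every basis made of these forms contains an active one. Averaging over the Galois translates of a basis, we see that each basis contains exactly one, and that exactly $m/d$ forms are active. Any two active forms are proportional, since otherwise they would belong to a common basis. Hence the line $E\lambda$ has exactly $d$ conjugates. After scaling, $\lambda$ is an isomorphism onto a subfield $F$ of degree $d$. The active $\tau$ all have the same restriction to $F$. This is case (a) of the theorem.

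\smallskip
(b) \emph{$\q$ has dimension two.} We show that this is impossible. Let $x,x'$ be a basis of $\q$ with $[x,x']=x'$, and let $\psi\colon\g\to E$ be the coordinate along $x$. Put
\[
\mathfrak a=\ker\psi,\qquad d_1=\dim\mathfrak a,\qquad d_2=d-d_1,\qquad F_0=\Qp(\psi(\g)),\qquad r=[F_0:\Qp].
\]
Both $d_1$ and $d_2$ are positive, because $\g$ spans $\q$. An element $a\in\g$ acts on $\mathfrak a\subset Ex'$ as multiplication by $\psi(a)$. So $\mathfrak a$ is a vector space over $F_0$, and $r$ divides $d_1$. Moreover, $\Tr\ad=d_1\bar\psi$, where $\bar\psi=\frac1m\Tr_{E/\Qp}\circ\,\psi$.

Let $\kappa=\sum_\tau\wt(\tau\circ\rho)$. The section $\omega(x')$ is nonzero, and it transforms under $G'$ by the character $\rho(g)\exp\psi(\log g)$. The exterior product in (i) transforms by $\det\Ad\cdot\prod_j(\sigma_j\circ\rho)$. Counting the zeros of these two sections, we get
\[
\kappa+m\bar\psi(\Theta)=m/d,\qquad d\kappa+md_1\bar\psi(\Theta)=m.
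\]
Hence $d_2\bar\psi(\Theta)=0$. Since $\bar\psi$ is $\Qp$-linear, it is zero. So $\psi(\g)$ is a proper subspace of $F_0$, and $0<d_2<r$.

For $\sigma\in\Gal(E/F_0)$, the form $\xi=\omega^\sigma$ satisfies
\[
\xi([a,b])=\psi(a)\xi(b)-\psi(b)\xi(a).
\]
A solution of this equation is $F_0$-linear on $\mathfrak a$, and it is a multiple of $\psi$ if it vanishes on $\mathfrak a$. So these conjugates span a space of dimension $l\leq d_1/r+1$. By (ii), $d$ divides $lr$, and $lr\leq d_1+r<2d$. Thus $lr=d$. Then $r$ divides $d_2=d-d_1$, a contradiction.

\smallskip
(c) \emph{$\q$ is a form of $\mathfrak{sl}_2$.} By Part 1, $\g\otimes E$ embeds in the product of the conjugates of $\q$. So it is the product of the distinct ones, which the Galois group permutes transitively. Therefore $\g=\mathfrak{sl}_1(D)$ for a quaternion algebra $D$ over a subfield $F_0\subset E$, with $\q=\g\otimes_{F_0}E$ and $d=3[F_0:\Qp]$. Since $\ker\omega$ is a Borel subalgebra, $\omega$ is isotropic for the dual of the Killing form.

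By \eqref{basis}, $\cN$ is the direct sum of its intersections with the duals of the simple factors. So $\Theta$ lies in a single factor of $\g\otimes\Cp$. Let $\cN_\q\subset\q^*\otimes\OO_{\cX_E}$ be the summand spanned by the $\omega^\sigma$ with $\sigma\in\Gal(E/F_0)$. From now on, we consider only these conjugates. We have $\cN_\q=\q^*\otimes\OO_{\cX_E}$, except at the points $y$ above $\infty$ where $\Theta$ lies in the factor $\q$. At such a point, there is an equivariant exact sequence
\[
0\longrightarrow(\q^*_{\Cp}/\Theta^\perp)(1)\longrightarrow\cN_\q(y)\longrightarrow\Theta^\perp\longrightarrow0.
\]
The Sen operator is $1$ on the left and $\ad^*\Theta$ on the right. It is diagonalizable in the middle, where three conjugates of $\omega$ form a basis of eigenvectors. If $\Theta$ were nilpotent, it would act on $\Theta^\perp$ by a nonzero nilpotent map. So $\Theta$ is semisimple, and the eigenvalues on $\cN_\q(y)$ are $1,b,-b$, with $b\neq0$.

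No conjugate lies in the left-hand line. Otherwise, its leading coefficient would be an isotropic eigenvector of $\ad^*\Theta$ which does not vanish at $\Theta$. But an eigenvector which does not vanish at $\Theta$ is Killing-dual to a multiple of $\Theta$, and is not isotropic. This has two consequences. First, $\omega$ spans a saturated line subbundle of $\q^*\otimes\OO_{\cX_E}$. Second, the eigenvalue $1$ is not simple. So $b=\pm1$, and the eigenvalues are $1,1,-1$.

Some conjugate has eigenvalue $-1$ at $y$. By Galois symmetry, each conjugate has eigenvalue $-1$ at some point of this kind. Fix a basis of three conjugates. Since $-1$ is simple, each conjugate is proportional to a member of this basis in some fibre of $\cN_\q$. By (i), it is generically proportional to it. Thus the line spanned by $\omega$ has exactly three conjugates over $F_0$.

By (ii), this line descends to an isotropic line subbundle of degree $-1$ over $\cX_F$, for a cubic extension $F/F_0$. If $D$ were split, every isotropic line subbundle would be the square of a line subbundle of $\OO^2_{\cX_F}$, and would have even degree. Hence $D$ is a division algebra. This is case (b) of the theorem.\qed

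\section{Proof of Theorem B}\label{sec:B}

The cubic extension found above suggests where to look for examples: in the deformation space of a formal module of height two over a cubic extension of $F_0$.

We change notation. Let $F_0$ be a finite extension of $\Qp$, with uniformizer $\varpi$ and residue field of cardinality $q_0$. Let $F_2$, $F$ and $K$ be its unramified extensions of degrees $2$, $3$ and $6$. Put $q=q_0^3$, and let $k=\mathbb F_{q^2}$ be the residue field of $K$. The quaternion division algebra over $F$ is $D_F=K[\Pi]$, where $\Pi^2=\varpi$ and $\Pi$ conjugates $K$ by the nontrivial automorphism over $F$. Its subalgebra $D=F_2[\Pi]$ is the quaternion division algebra over $F_0$. Put $\Gamma=\OO_D^\times/\OO_{F_0}^\times$. Its Lie algebra is $\mathfrak{sl}_1(D)$, of dimension $d=[F:\Qp]$.

\begin{thmB}[Precise form]
There is a totally ramified Galois extension $K_\infty/K$ with group $\Gamma$ whose field of norms admits a lift with $E=K$. In this lift, $F_\gamma\in\OO_K[[T]]$ for all $\gamma$, and $P$ converges on an annulus $r<|T|<1$.
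\end{thmB}

We first construct the lifted action. We then recognize its reduction as a field of norms.

\subsection{The action on the deformation space}

Let $\cG_0$ be the formal $\OO_F$-module of height $2$ over $k$ with $[\varpi](X)=X^{q^2}$, obtained by reducing the Lubin--Tate group with logarithm $\sum X^{q^{2i}}/\varpi^i$. Its endomorphism ring is $\OO_{D_F}$, with $\Pi=X^q$. By \cite{Dr}, it has a universal deformation $\cG$ over $\OO_K[[u]]$. Modulo $\varpi$, the series $[\varpi](X)$ is a series $uX^q+\cdots$ in $X^q$. The group $\OO_{D_F}^\times$ acts on $\OO_K[[u]]$, and $\OO_F^\times$ acts trivially. In particular, $\Gamma$ acts.

\begin{lem}\label{can}
\emph{1.} There is an overconvergent lift $u\mapsto P(u)$ of the $q^2$-Frobenius of $k((u))$ which commutes with $\OO_{D_F}^\times$.

\emph{2.} The group $1+p^n\OO_{D_F}$ acts trivially on $k[[u]]/(u^{p^{nd}})$ for $n\geq1$.
\end{lem}

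\begin{proof}
1. Let $\mathcal A=\OO_K[[u,u']]/(u^Nu'-\varpi)$, with $N$ large. This complete local domain embeds in the $\varpi$-adic completion $A$ of $\OO_K[[u]][1/u]$, and its elements converge on an annulus. The action of $\OO_{D_F}^\times$ extends to $\mathcal A$, since each of its elements multiplies $u$ by a unit of $\mathcal A$.

Modulo $\varpi$, the Weierstrass polynomial of $[\varpi^2]$ is $X^{q^2}Q(X)$, where $Q(0)$ is $u^{q+1}$ times a unit. In $\mathcal A$, the resultant of these two factors is a power of $u$ times a unit. For $N$ large, Hensel's lemma therefore gives a monic factor over $\mathcal A$ congruent to $X^{q^2}$ modulo $u'$. It defines a finite flat subscheme $\mathcal C\subset\cG$. Over $A$, this is the connected part of $\cG[\varpi^2]$. Hence $\mathcal C$ is an $\OO_F$-submodule, preserved by the action.

Modulo $u'$, the quotient map $\cG\to\cG/\mathcal C$ is the $q^2$-Frobenius. So $\cG/\mathcal C$ is a deformation of $\cG_0$. It is classified by a map $u\mapsto P\in\mathcal A$, with $P\equiv u^{q^2}$ modulo $u'$. Each $\gamma\in\OO_{D_F}^\times$ is defined over $k$, so it commutes with the $q^2$-Frobenius of $\cG_0$. By universality, $u\mapsto P$ commutes with $\gamma$.

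2. Suppose that an endomorphism $a$ of $\cG_0$ lifts to $k[[u]]/(u^l)$. Since $[\varpi]$ is a series in $X^q$, the endomorphism $\varpi a$ lifts to $k[[u]]/(u^{ql})$. So $1+\varpi^ja$ lifts to an automorphism modulo $u^{q^j}$, and acts trivially on this quotient. We take $j=n\,e(F/\Qp)$, for which $q^j=p^{nd}$.
\end{proof}

\subsection{The period of the generic point}

Let $\Omega$ be the completed algebraic closure of $k((u))$. Let $\mathfrak G$ be the group of continuous automorphisms of $\Omega$ which restrict on $k((u))$ to an element of $\Gamma$.

The Tate module of $\cG(\mathfrak m_\Omega)$ is free of rank one over $\OO_F$. Choose a generator $(s_n)_{n\geq1}$, so that $[\varpi]s_1=0$, $s_1\neq0$ and $[\varpi]s_{n+1}=s_n$. Since $[\varpi](X)\equiv X^{q^2}$ modulo $u$, the limit $s=\lim s_n^{q^{2n}}$ exists, and $s^{1/q^{2n}}\equiv s_n$ modulo $u$. We regard $s$ as an element of the $D_F$-vector space $\cG_0(\mathfrak m_\Omega)$. An element $\delta\in D_F^\times$ preserves the absolute value of a nonzero vector if and only if $\delta\in\OO_{D_F}^\times$.

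\begin{lem}\label{per}
The closed perfect subfield of $\Omega$ generated by $k$ and $s$ contains $u$. The orbit of $s$ under $\mathfrak G$ is $\OO_F^\times\OO_D^\times s$. The group $\Gamma$ acts faithfully on $k((u))$.
\end{lem}

\begin{proof}
The Newton polygon of $[\varpi]$ gives $|s_n|=|u|^{1/e_n}$, where $e_n=q^{2n-1}(q-1)$. There are $e_n$ points of exact order $\varpi^n$, counted with multiplicity. Hence $k((u))(s_n)=k((s_n))$, and the Galois group of $k((u))$ acts transitively on the generators of the Tate module.

Let $M$ be the completion of $\bigcup_nk((s_n))$. The closed $k$-algebra generated by the $s^{1/p^j}$ lies in $\OO_M$ and surjects onto $\OO_M/u$. It contains $s^{(q-1)/q}$, which has the same absolute value as $u$. By successive approximation, it equals $\OO_M$. This proves the first assertion.

The construction of $s$ is functorial for isomorphisms of formal modules. So an extension to $\Omega$ of the action of $\delta\in\OO_D^\times$ maps $s$ into $\OO_F^\times\delta^{\pm1}s$, the sign depending on the convention for the action. By transitivity, every element of this set occurs. If $\delta$ acts trivially on $k((u))$, then $\delta\in\OO_F^\times\cap D=\OO_{F_0}^\times$.
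\end{proof}

\subsection{An invariant untilt}

Let $B$ be the Fargues--Fontaine ring of $\Omega$ with coefficients in $F_0$, and let $\varphi$ be its $q_0$-Frobenius. We use the following facts from \cite{FF}, which hold for every complete algebraically closed extension of $\Omega$.
\begin{enumerate}
\item The map $x\mapsto\sum_{i\in\mathbb Z}\varpi^{-i}[x^{q^{2i}}]$ identifies $\cG_0(\mathfrak m_\Omega)$ with $B^{\varphi^6=\varpi}$. It is $K$-linear, and $\Pi$ acts as $\varphi^3$.
\item The space $B^{\varphi^j=\varpi}$ is the space of sections of the stable bundle $\OO(1/j)$ on the curve for $F_0$. The endomorphism algebra of $\OO(1/2)$ is $F_2[\varphi]\simeq D$.
\item The zeros of a nonzero $t\in B^{\varphi^3=\varpi}$ form one $\varphi^3$-orbit of untilts of $\Omega$. Two such elements with a common zero are proportional over $F$.
\end{enumerate}
For $0\neq x\in B^{\varphi^6=\varpi}$, define a nonzero morphism $\tau_x\colon\OO(1/3)\to\OO(1/2)$ by
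\[
\tau_x(t)=tx+\varpi^{-1}\varphi^2(tx)+\varpi^{-2}\varphi^4(tx)
=x\,t+\varpi^{-1}\varphi^4(x)\,\varphi(t)+\varpi^{-1}\varphi^2(x)\,\varphi^2(t).
\]
The second expression shows that this is a morphism of bundles and that it determines $x$. The first one gives
\begin{equation}\label{tau}
\tau_{\lambda x}(t)=\tau_x(\lambda t)\quad(\lambda\in F),\qquad \tau_{\delta x}=\delta\circ\tau_x\quad(\delta\in D),
\end{equation}
where $\Pi$ acts on $\OO(1/2)$ as $\varphi$. The image of $\tau_x$ has slope between $1/3$ and $1/2$. So $\tau_x$ is surjective, and its kernel is a line bundle of degree $0$. Let $t_x\in B^{\varphi^3=\varpi}$ generate this kernel.

\begin{lem}\label{orbit}
The elements $t_x$ and $t_{x'}$ have a common zero if and only if $x'\in F^\times D^\times x$.
\end{lem}

\begin{proof}
By \eqref{tau}, the line $Ft_x$ depends only on the orbit $F^\times D^\times x$. Conversely, suppose that $t_{x'}=\lambda t_x$ with $\lambda\in F^\times$. Then $\tau_{\lambda x'}$ and $\tau_x$ are surjections with the same kernel. So $\tau_{\lambda x'}=\delta\circ\tau_x$ for some $\delta\in D^\times$, and $\lambda x'=\delta x$.
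\end{proof}

By Lemmas~\ref{per} and~\ref{orbit}, $\mathfrak G$ permutes the zeros of $t_s$. These zeros have distinct radii, and $\mathfrak G$ acts on $\Omega$ by isometries. So it fixes each of them. Choose one zero. It gives a complete algebraically closed extension $C$ of $K$ with $C^\flat=\Omega$, on which $\mathfrak G$ acts $K$-linearly.

\begin{prop}\label{gal}
The field $C$ is the completed algebraic closure of $K$, and $\mathfrak G=G_K$.
\end{prop}

\begin{proof}
Let $j_1,j_2\colon C\to C'$ be isometric $K$-embeddings into a complete algebraically closed field. We claim that $j_2=j_1\circ g$ for some $g\in\mathfrak G$.

Put $x_i=j_i^\flat(s)$. Both $t_{x_1}$ and $t_{x_2}$ vanish at the untilt $C'$ of $C'^\flat$. By Lemma~\ref{orbit}, $x_2\in F^\times D^\times x_1$. Since $|x_1|=|x_2|$ and $F/F_0$ is unramified, we have $x_2\in\OO_F^\times\OO_D^\times x_1$. By Lemma~\ref{per}, after composing $j_1$ with an element of $\mathfrak G$, we may assume that $x_1=x_2$. Then $j_1^\flat$ and $j_2^\flat$ agree on $k((u))$, again by Lemma~\ref{per}. So they differ by an automorphism of $\Omega$ over $k((u))$. This proves the claim.

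In particular, $j_1$ and $j_2$ have the same image. Suppose that some $b\in C$ lies at positive distance $r$ from the closure $\Cp$ of $\bar K$. Choose $\epsilon\notin C$ in an extension of $C$, with $|\epsilon|<r$. Then $|b+\epsilon-a|=|b-a|$ for all $a\in\Cp$. So $b\mapsto b+\epsilon$ defines an isometric embedding of $\Cp(b)$. It extends to an isometric embedding of $C$ into a larger field, whose image is not $C$. This is a contradiction, so $C=\Cp$. The claim with $C'=C$ and $j_1=\mathrm{id}$ now shows that $\mathfrak G=G_K$.
\end{proof}

\begin{proof}[Proof of the precise form of Theorem B]
By Proposition~\ref{gal}, $G_K$ acts on $k((u))\subset\Cb$ through a continuous surjection onto $\Gamma$. Let $K_\infty$ be the fixed field of its kernel. By the Ax--Sen--Tate theorem, the tilt of $\widehat K_\infty$ is the completed perfection of $k((u))$. In particular, $K_\infty/K$ is totally ramified.

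This tilt is also the completed perfection of the field of norms $\XX$. We use the theorem of Berger and Rozensztajn \cite[Theorem A]{BR}: if an element $x$ of the tilt satisfies $v(\gamma x-x)\geq cp^{nd}-c'$ for all $n$ and all $\gamma\in\Gamma_n$, with $c>0$ and $d=\dim\Gamma$, then $x\in\XX^{1/p^j}$ for some $j$. By Lemma~\ref{can}, this applies to $u$.

So $\XX^{1/p^j}$ is a finite extension of $k((u))$ with the same completed perfection. Such an extension is purely inseparable. Hence a power of Frobenius gives a $\Gamma$-equivariant isomorphism $\XX\simeq k((u))$. We use it to identify the residue field of $E=K$ with the constants of $\XX$. The action on $\OO_K[[u]]$ and the series $P$ of Lemma~\ref{can} then form the required lift, with $T=u$.
\end{proof}

\section{Examples}\label{sec:ex}

In these examples, the extensions are assumed to be totally ramified.

\begin{example}[Solvable groups]
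If $\g$ is solvable and nonabelian, there is no lift. This applies to the false Tate curve extension $K(\mu_{p^\infty},a^{1/p^\infty})$, for any $K$ and any $a\in K^\times$ which is not a root of unity. Thus Theorem~A extends the non-liftability result of \cite{Yu} to all base fields and all coefficient fields.
\end{example}

\begin{example}[Linear groups]
There is no lift if $\Gamma$ is open in $\mathrm{GL}_n(\mathbb Z_p)$ or $\mathrm{SL}_n(\mathbb Z_p)$, with $n\geq2$. Note that $\mathfrak{sl}_2(\Qp)$ is excluded, while its nonsplit form occurs.
\end{example}

\begin{example}[An abelian extension with no lift]
Let $\chi_K\colon G_K\to\OO_K^\times$ be a Lubin--Tate character, and let $b\in K$ have degree at least $3$ over $\Qp$. The characters $\Tr_{K/\Qp}\log\chi_K$ and $\Tr_{K/\Qp}(b\log\chi_K)$ cut out a $\mathbb Z_p^2$-extension, with $\Theta=(1,b)$. In case (a) of Theorem~A, the line $\Cp\Theta$ would be defined over a quadratic field. So there is no lift, although this extension is contained in a Lubin--Tate extension.
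\end{example}

\section{Appendix}

We prove the estimate used in Proposition~\ref{sen}. It is a version of the nontriviality of the class of $\log\chi$ in $H^1(G_K,\Cp)$ \cite{Ta} which is uniform along the tower. We return to the notation of Sections 2--4. Let $H_n$ be the group of $g\in G'$ whose image lies in $\Gamma_n$ and which satisfy $\chi(g)\equiv1$ modulo $p^n$. We write $\log g\in\g$ for the logarithm of the image of $g$. We normalize $|p|=1/p$ and fix a norm on $\g^*\otimes\Cp$.

\begin{lem}\label{app}
There is a constant $c>0$ with the following property, for all large $n$. Let $b\in\Cp$, $\lambda\in\g^*\otimes\Cp$ and $\varepsilon\geq p^{-2n}|\lambda|$. If
\[
|g(b)-b-\lambda(\log g)|\leq\varepsilon\qquad\text{for all }g\in H_n,
\]
then $p^{-n}|\lambda(\Theta)|\leq c\,\varepsilon$.
\end{lem}

\begin{proof}
All implied constants are independent of $n$, $b$, $\lambda$ and $\varepsilon$. Let $K_{(n)}$ be the fixed field of $H_n$. The image of $G'$ in $\Gamma\times\mathbb Z_p^\times$ is a Lie group with open projections. So $\log(H_n)\supset p^{n+O(1)}\g_0$ and $\log\chi(H_n)\supset p^{n+O(1)}\mathbb Z_p$. We use Ax's lemma \cite{Ax}: an element of $\Cp$ which the absolute Galois group of an algebraic extension moves by at most $\varepsilon$ is within $O(\varepsilon)$ of that extension, with a constant depending only on $p$.

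\smallskip
1. \emph{Descent of $\lambda$.} For $g,g'\in H_n$, we have $\log(g'g)=\log g'+\log g+O(p^{-2n})$ and
\[
g'(g(b)-b)=(g'g(b)-b)-(g'(b)-b).
\]
Hence $g'$ moves $\lambda(\log g)$ by $O(\varepsilon)$. By Ax's lemma, we can change $\lambda$ by $O(p^n\varepsilon)$ so that it takes values in $K_{(n)}$ on $\g$. This affects the hypothesis and the conclusion only through the constants.

\smallskip
2. \emph{Reduction to the cyclotomic character.} Choose a faithful matrix representation $U$ of an open subgroup of $\Gamma$. Extend $\lambda$ to all matrices by a fixed $\Qp$-linear projection onto $\g$. By the construction of the Sen operator \cite{Se2}, for $G'$ small there are an invertible matrix $M$ over $\Cp$ and a matrix $\Theta_0$ with entries fixed by $G'$ such that
\[
U(g)\,g(M)=M\exp(\Theta_0\log\chi(g))\quad(g\in G'),\qquad\Theta=M\Theta_0M^{-1}.
\]
So, for $g\in H_n$,
\[
g(M)M^{-1}=1-\log g+\Theta\log\chi(g)+O(p^{-2n}).
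\]
By Ax's lemma, there is a matrix $M_n$ over $K_{(n)}$ with $M-M_n=O(p^{-n})$. Put
\[
b'=b+\lambda(MM_n^{-1}-1),\qquad\kappa=\lambda(M_n\Theta_0M_n^{-1})\in K_{(n)}.
\]
Then $p^{-n}|\kappa-\lambda(\Theta)|=O(\varepsilon)$, and
\begin{equation}\label{cyc}
|g(b')-b'-\kappa\log\chi(g)|=O(\varepsilon)\qquad(g\in H_n).
\end{equation}

\smallskip
3. \emph{Normalized traces.} By \eqref{cyc} and Ax's lemma, we may assume that $b'$ belongs to $K'=K_{(n)}(\mu_{p^l})$ for some $l\geq n$. The upper ramification breaks of $K_{(n)}$ over $K$ are at most $en+O(1)$, by Sen's theorem recalled before \eqref{ram}. So the different of $K_{(n)}/\Qp$ has $p$-adic valuation at most $n+O(1)$. The different of $K'/\Qp$ has valuation at least $l-1$. Hence the trace from $K'$ to $K_{(n)}$ maps integers to multiples of $p^{\,l-n-O(1)}$.

As $[K':K_{(n)}]$ divides $p^{l-n}$, the normalized trace has norm $O(1)$. It kills $g(b')-b'$ and fixes $\kappa\log\chi(g)$. Applying it to \eqref{cyc} gives $|\kappa\log\chi(g)|=O(\varepsilon)$ for all $g\in H_n$. Therefore $p^{-n}|\kappa|=O(\varepsilon)$, and the lemma follows.
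\end{proof}

\end{document}
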